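# Optimal Logarithmic Bounds on Sobolev Norms for Time Dependent Linear Schrödinger Equations on Tori

Claude

*Autonomous unpublished manuscript*

**Table of Contents**

1. Introduction and statement of the theorems
2. Resonant clusters
3. Long resonant paths
4. Two estimates on the flow
5. Bounds on Sobolev norms

## 1. Introduction and statement of the theorems

The subject of this paper is the equation
$$i\partial_t u=-\Delta u+V(x,t)u \tag{1.1}$$
on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, where $V$ is real. We call $V$ *analytic* if it extends to a bounded holomorphic function on some strip $|\mathrm{Im}\,x|,|\mathrm{Im}\,t|<\rho_0$. No smallness or quasi-periodicity is assumed. We put $\|u\|_{H^s}^2=\sum_j(1+|j|^2)^s|\hat u(j)|^2$ and look for the smallest $\varsigma$ such that
$$\|u(t)\|_{H^s}\le C_s\Big(\|u(0)\|_{H^s}+[\log(|t|+2)]^{\varsigma s}\|u(0)\|_{L^2}\Big) \tag{1.2}$$
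for all $s>0$, $t\in\mathbb R$ and $u(0)\in H^s$. An exponent $\kappa$ is *attained* in a class of potentials if, for some $V$ in the class, the solution with $u(0)=1$ satisfies
$$\|u(t)\|_{H^s}\ge c_s[\log(t+2)]^{\kappa s}\qquad (c_s>0) \tag{1.3}$$
for all $s>0$ and $t\ge0$.

**Theorem 1.** *In the class of analytic potentials the following hold.*

*(i) In every dimension, (1.2) holds with $\varsigma=d+1$.*

*(ii) If $d\ge54$, the exponent $d+1$ is attained, so it is optimal.*

*(iii) In every dimension, the exponent $d$ is attained. For $d=2$, (1.2) holds with every $\varsigma>7/3$.*

More generally, for $\alpha,\beta\ge1$ let $G^{\alpha,\beta}$ be the class of real $V$ satisfying, for some $A$ and all $\mu,m$,
$$|\partial_x^\mu\partial_t^mV(x,t)|\le A^{1+|\mu|+m}(|\mu|!)^\alpha(m!)^\beta\quad\text{on }\mathbb T^d\times\mathbb R. \tag{1.4}$$
The analytic class is $G^{1,1}$.

**Theorem 2.** *For $V\in G^{\alpha,\beta}$, (1.2) holds with*
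$$\varsigma=\beta\quad(d=1),\qquad \varsigma=(d-1)\alpha+\max(\beta,2\alpha)\quad(d\ge2). \tag{1.5}$$
*If $\beta\ge\alpha$, the exponent $(d-1)\alpha+\beta$ is attained in $G^{\alpha,\beta}$, and for $d\ge54$ so is $(d+1)\alpha$. Hence (1.5) is optimal in every dimension if $\beta\ge2\alpha$, and in all dimensions $d\ge54$ if $\beta\ge\alpha$.*

*Remark.* The potentials realizing (1.3) can be taken arbitrarily small, and they tend to zero as $t\to\infty$. The number 54 has not been optimized, but (iii) shows that (ii) needs some restriction on $d$. For $2\le d\le53$ we do not determine the optimal analytic exponent. It lies in $[2,7/3]$ for $d=2$, and in $[d,d+1]$ otherwise.

For smooth potentials with bounded derivatives, Bourgain [B2] proved that Sobolev norms grow more slowly than every power of $t$; see [D, BM, BLM] for extensions. In [B1] he obtained logarithmic bounds for analytic quasi-periodic potentials when $d=1$, and for small ones when $d=2$. Wang [W] treated all analytic potentials on the circle, with the bound $C_s[\log(|t|+2)]^{\varsigma s}\|u(0)\|_{H^s}$ for some $\varsigma>3$. Maspero and Robert [MR] lowered this to $\varsigma=1$ and observed that an example in [B1] makes it optimal. So the analytic exponent on the circle is known.

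In higher dimensions, Fang and Zhang [FZ] proved a logarithmic bound for Gevrey potentials, using Bourgain's partition of $\mathbb Z^d$. Wu and Xue [WX] recently carried that method over to Denjoy–Carleman classes. In the opposite direction, Chabert [C] constructed a smooth decaying potential on $\mathbb T^2$ with growth at least $(\log t)^{(1-\delta)s}$ for every $\delta>0$. To our knowledge, the optimal exponent was not known in any of the classes (1.4) for any $d\ge2$.

The proof reduces both bounds to a question on lattice points. Up to time $e^{c\ell}$, a potential in $G^{\alpha,\beta}$ can effectively couple the modes $j,j'$ only if $|j-j'|\lesssim\ell^\alpha$ and $\big||j|^2-|j'|^2\big|\lesssim\ell^\beta$. In sect. 2 we bound the diameter of the resulting clusters. Such clusters go back to Bourgain, see also [BM]. The sharp bound comes from weighting each resonance by the covolume of its lattice, an idea taken from Pöschel's proof of Nekhoroshev's theorem [P].

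The main difficulty is to show that this bound is reached in the analytic case. A point of size $N$ has on average about $\ell^d/N$ neighbours, which suggests the exponent $d$. The proposition in sect. 3 shows that this prediction fails in high dimensions, by building paths out of arcs of lattice parabolas.

In sect. 4 we block diagonalize the equation, in the spirit of [D, FZ] but by a single fixed point argument. We also show how a pulse moves mass from one mode to another. This is the familiar two-level Rabi transition, and successive resonant transfers are also the mechanism of [C]. The theorems are proved in sect. 5.

## 2. Resonant clusters

Let $K,E\ge1$. We call $|j|^2$ the *energy* of $j\in\mathbb Z^d$. A *$(K,E)$-step* is a pair of distinct points $j$, $j+k$ with
$$|k|\le K,\qquad \big||j+k|^2-|j|^2\big|\le E. \tag{2.1}$$
The connected components of the resulting graph are the *$(K,E)$-clusters*. Every step satisfies
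$$|j\cdot k|\le\tfrac12(E+|k|^2). \tag{2.2}$$

**Lemma 2.1.** *Every $(K,E)$-cluster has diameter at most $2^dK^{d-1}(E+K^2)$.*

*Proof.* Put $F=(E+K^2)/2$. For a subspace $W$ spanned by integer vectors, let $P_W$ be the orthogonal projection onto $W$. Let $[W]$ be the covolume of $W\cap\mathbb Z^d$ in $W$, with $[\{0\}]=1$. Since $[W]^2$ is a positive integer, $[W]\ge1$.

Let $S$ be a finite connected subgraph whose steps span a space $W$ of dimension $r$. We claim that
$$[W]\,|P_Wj|\le(2^r-1)K^{r-1}F\qquad\text{for all }j\in S. \tag{2.3}$$
This is trivial for $r=0$. For $r\ge1$, start from $j$ and add steps of $S$ one at a time, keeping the graph connected, until they span $W$. Just before the last addition we have a connected graph $S'\ni j$ whose steps span a space $W'$ of dimension $r-1$. The last step goes from some $j_1\in S'$ to $j_1+k$.

Put $\nu=k-P_{W'}k\neq0$. Then $[W]\le[W']|\nu|$, and $[W']\le K^{r-1}$ by Hadamard's inequality. Since $j-j_1\in W'$, (2.2) gives
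$$|j\cdot\nu|=|j_1\cdot\nu|\le F+K|P_{W'}j_1|.$$
As $|P_Wj|\le|P_{W'}j|+|j\cdot\nu|/|\nu|$, we obtain
$$[W]\,|P_Wj|\le[W']\big(K|P_{W'}j|+K|P_{W'}j_1|+F\big).$$
The induction hypothesis for $S'$ now yields (2.3). Finally, $j-j'=P_Wj-P_Wj'$ for $j,j'\in S$. $\square$

The upper bounds will use the clusters only through the property
$$\max_{j\in\mathcal C}|j|\le2\Big(N+\min_{j\in\mathcal C}|j|\Big)\quad\text{for every cluster }\mathcal C. \tag{2.4}$$
By Lemma 2.1 it holds with $N=2^dK^{d-1}(E+K^2)$. For $d=1$ it holds with $N=E$, because a step with $|j|\ne|j'|$ has $|j|+|j'|\le E$. In the plane there is the following improvement.

**Lemma 2.2.** *If $d=2$ and $K=E=L$ is large, then (2.4) holds with $N=L^{7/3}\log L$.*

*Proof.* Suppose (2.4) fails for $\mathcal C$. Put $\rho=N+\min_{\mathcal C}|j|$ and $M=\rho/L^2$. By Lemma 2.1,
$$L^{1/3}\log L\le M\le8L.$$
The cluster crosses the annulus $\rho\le|j|\le2\rho$. So the annulus contains a path without repetitions that has at least $\rho^2/L=M^2L^3$ interior points. By (2.2), its steps satisfy $|j\cdot k|\le L|k|$.

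We first confine the path to a sector. Let $p\in\mathbb Z^2$ with $0<|p|\le M/20$, and let $j$ be a point of the path within distance $3L$ of the line $\mathbb Rp$. A step from $j$ with $k\cdot p\neq0$ would have
$$|j\cdot k|\ge\rho/(2|p|)-3L^2>L^2.$$
Hence $k\perp p$, and then $j$ is within distance $L$ of the line. It follows that the path either stays within distance $L$ of the line or stays on one side of it.

Take $p=(Q,i)$ and $p=(i,Q)$ with $|i|\le Q=\lfloor M/30\rfloor$. We see that the directions of the points of the path lie, up to sign, in an angle $O(1/M)$. The same is true of the steps, which are perpendicular to the points up to an angle $O(L/\rho)$.

Let $\mathcal P$ be the set of primitive vectors parallel to steps of the path. Two non-parallel integer vectors of length at most $q$ make an angle at least $q^{-2}$. So $\mathcal P$ has $O(1+q^2/M)$ elements of length at most $q$, and
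$$\sum_{k_0\in\mathcal P,\ |k_0|\le q}|k_0|^{-1}=O(1+q/M). \tag{2.5}$$
There are two kinds of interior points $j$.

(a) *The two steps at $j$ are parallel to $k_0\in\mathcal P$.* Among $j$ and its two neighbours, two points have coordinates $\tau_1,\tau_2$ along $k_0/|k_0|$ with $\tau_1\tau_2\ge0$. Since $|\tau_1-\tau_2|\ge|k_0|$ and $|\tau_1^2-\tau_2^2|\le2L$, we have
$$|k_0|\le|\tau_1|+|\tau_2|\le2L/|k_0|.$$
Thus $|k_0|\le\sqrt{2L}$ and $|j\cdot k_0|\le3L$. This leaves $O(L\rho/|k_0|)$ points for each $k_0$. By (2.5) there are $O(ML^3+L^{7/2})$ in all.

(b) *The two steps $k,k'$ from $j$ have $\delta=|\det(k,k')|\ge1$.* Then $\delta|j|\le|j\cdot k||k'|+|j\cdot k'||k|\le2L^3$, so $\delta\le L$. Given $k,k'$, the vector $(j\cdot k,j\cdot k')$ lies in a square of side $L$ and in a lattice of index $\delta$ containing $\delta\mathbb Z^2$. This leaves $O(L^2/\delta)$ points.

Given $\delta$, we have $k=mk_0$ with $m\mid\delta$ and $k_0\in\mathcal P$, and then there are $O(L/|k_0|)$ choices of $k'$. By (2.5) the number of points of this kind is
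$$O\Big(\frac{L^4}{M}\sum_{\delta\le L}\sum_{m\mid\delta}\frac1\delta\Big)=O\big(L^4M^{-1}\log^2L\big).$$

Hence $M^2L^3=O(ML^3+L^{7/2}+L^4M^{-1}\log^2L)$. For large $L$ this contradicts $M\ge L^{1/3}\log L$. $\square$

## 3. Long resonant paths

In this section $E\ge K\ge2$ are integers. Two points are *joined* in a set if they are connected within it by $(O(K),O(E))$-steps. In each lemma, the implied constants in the conclusion depend only on those in the hypotheses. Concatenating paths does not increase the constants, and the lemmas are nested to a depth bounded in terms of the dimension. So the final constants depend only on the dimension.

Let $\Lambda$ be a lattice of integer vectors. We say that $\eta\in\Lambda$ *absorbs* $\omega\in\mathbb R$ in $\Lambda$ if there are points $\xi,\xi'$, both joined to $\eta$ in $\Lambda$, such that
$$\xi'-\xi=O(K),\qquad|\xi'|^2-|\xi|^2=\omega+O(E). \tag{3.1}$$
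It then absorbs $-\omega$ too. It absorbs an interval if it absorbs each element, with uniform constants.

**Proposition.** *(a) For $m\ge0$, the origin absorbs $[0,15K^mE]$ in $\mathbb Z^m$.*

*(b) Let $K=E=L=B^4$, where $B$ is a sufficiently large even integer. For $m\ge53$, the origin absorbs $[0,5L^{m+2}]$ in $\mathbb Z^m$.*

**Lemma 3.1.** *(i) Let $y,y'$ be integer vectors orthogonal to $\Lambda$, with $y'-y=O(K)$. If $\eta$ absorbs $|y'|^2-|y|^2$ in $\Lambda$, then $\eta+y$ and $\eta+y'$ are joined in $(\Lambda+y)\cup(\Lambda+y')$.*

*(ii) Let $R\ge3K$ be an integer and $e\perp\Lambda$ a coordinate vector. If $\eta$ absorbs $[R,5R]$ in $\Lambda$, then $\eta+Re$ absorbs $[0,5RK]$ in $\Lambda+\mathbb Ze$. If $\eta$ absorbs $[0,5R]$ in $\Lambda$, then $\eta$ itself absorbs $[0,5RK]$ in $\Lambda+\mathbb Ze$.*

*Proof.* (i) With $\xi,\xi'$ as in (3.1), go from $\eta+y$ to $\xi'+y$, then in one step to $\xi+y'$, and from there to $\eta+y'$.

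(ii) Given $\omega\in[0,5RK]$, let $n\ge-1$ be the largest integer with $(R+n)^2-R^2\le\omega-R$. Then $n\le5K/2\le R-1$, and
$$\omega'=\omega-(R+n)^2+R^2\in[R,5R].$$
By (i), $\eta+ze$ and $\eta+(z+1)e$ are joined for $R-1\le z\le2R-2$. So if $\xi,\xi'$ realize $\omega'$ in (3.1), then $\xi+Re$ and $\xi'+(R+n)e$ are joined to $\eta+Re$ and realize $\omega$. Under the stronger hypothesis, (i) also joins $\eta$ to $\eta+Re$. $\square$

The origin of the zero lattice trivially absorbs $[0,15E]$. So Lemma 3.1 (ii) proves part (a) of the proposition. From now on $K=E=L=B^4$, and we need to gain one more factor $L$.

*The blocks*

A *fine block* uses five coordinate vectors $f_1,\dots,f_5$. It is the lattice generated by
$$c=Lf_1-f_2,\quad b=Lf_2-f_3,\quad a=Lf_3-f_4,\quad c'=Lf_4-f_5.$$
These vectors have energy $L^2+1$. Consecutive ones have scalar product $-L$, and the other pairs are orthogonal. For an integer $U$ with $0\le U\le2B^2$, put
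$$\zeta(U)=U(b-c')-\lfloor4U^3/L\rfloor\,c.$$
Then
$$\zeta(U)\cdot a=0,\qquad\zeta(U)\cdot b=L^2U+4U^3+O(L), \tag{3.2}$$
$$\zeta(U)=O(LB^2),\qquad\zeta(U+1)-\zeta(U)=O(L). \tag{3.3}$$

A *coarse block of level $i\in\{1,2,3\}$* uses three coordinate vectors $f_1,f_2,f_3$. It is generated by
$$b_i=Lf_1-f_2,\qquad a_i=(B^i+1)f_1+Lf_2-f_3.$$
Thus
$$|b_i|^2=L^2+1,\qquad|a_i|^2=L^2+O(LB^i),\qquad a_i\cdot b_i=LB^i. \tag{3.4}$$

A *family* consists of two fine blocks and one coarse block of each level, on disjoint sets of coordinates. It uses 19 coordinates. Let $v$ be a further coordinate vector, and let $\Lambda_0$ be the orthogonal sum of $\mathbb Zv$ and the blocks of a family.

Fix one of the two fine blocks. For $0\le i\le3$, call $j\in\Lambda_0$ *$i$-tuned with parameter $U$* if its component in that block is $\zeta(U)$, its components in the coarse blocks of level at most $i$ vanish, and
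$$z:=j\cdot v=L^2/2+w,\qquad w=2U^2+O(B^2). \tag{3.5}$$
In particular $w=O(L)$. These conditions make the energy vary slowly along certain lattice parabolas through $j$. Each parabola increases the tolerated change of energy by a factor $B$.

**Lemma 3.2.** *Let $j,j'$ be $i$-tuned with parameters $U,U'$. Suppose that $|U-U'|\le1$, $j'-j=O(L)$, and*
$$\omega:=|j'|^2-|j|^2=O(LB^{i+1}).$$
*Then $j$ and $j'$ are joined in $\Lambda_0$.*

*Proof.* For integers $n=O(B)$ and $\sigma\in\{0,\pm1\}$ we shall define displacements $\Phi(n,\sigma)$ attached to $j$, with $\Phi(0,0)=0$. Primes denote the corresponding objects for $j'$. For suitable $n,\sigma$ we follow the route
$$j\ \to\ j+\Phi(n,0)\ \to\ j'+\Phi'(n,\sigma)\ \to\ j'+\Phi'(0,\sigma)\ \to\ j'. \tag{3.6}$$
Along the first and third arrows, the first argument is changed by one unit at a time. Every move will have length $O(L)$, so only the energies need checking.

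Let $i=0$. Put
$$\Phi(n,\sigma)=nb+\sigma a-hv,\qquad h=n^2+2Un+\sigma^2.$$
By (3.2) and (3.5), $j\cdot a=0$ and $g:=j\cdot b-2Uz=O(L)$. Hence
$$\begin{aligned}|j+\Phi(n,\sigma)|^2-|j|^2&=2n(g-L\sigma)+(1-2w)(n^2+\sigma^2)+h^2\\&=2n(g-L\sigma)+4Un^3+O(L).\end{aligned} \tag{3.7}$$
In the second line we used $(4U^2-2w)n^2=O(B^4)$ and $n^4=O(B^4)$. Since $Un^2=O(L)$, every move along the first, third and fourth arrows changes the energy by $O(L)$.

As $(U'-U)n^3=O(L)$, the change along the second arrow is
$$\omega+2n(g'-g-L\sigma)+O(L).$$
Choose $\sigma=\pm1$ with $|g'-g-L\sigma|\ge L$. Since $\omega=O(LB)$, some integer $n=O(B)$ makes this change $O(L)$. This proves the case $i=0$.

Let $i\ge1$, and assume the lemma for $i-1$. Put
$$\Phi(n,\sigma)=nb_i+\sigma a_i-(n^2+\sigma^2)v.$$
Since $j\perp a_i,b_i$, (3.4) gives
$$|j+\Phi(n,\sigma)|^2-|j|^2=2LB^in\sigma-2wn^2+O(LB^i). \tag{3.8}$$
Take $\sigma=1$. As $wn=O(LB)$, the moves along the first, third and fourth arrows change the energy by $O(LB^i)$. As $w'-w=O(B^2)$, the change along the second arrow is $\omega+2LB^in+O(LB^i)$. This is $O(LB^i)$ for a suitable $n=O(B)$.

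Along the route the $v$-coordinate varies by $O(B^2)$. So all its points are $(i-1)$-tuned with parameter $U$ or $U'$, and the induction hypothesis joins consecutive ones. $\square$

**Lemma 3.3.** *The point $\frac12L^2v$ absorbs $[L^3,5L^3]$ in $\Lambda_0$.*

*Proof.* Let $\zeta_1,\zeta_2$ be the maps $\zeta$ of the two fine blocks. For $0\le U_1,U_2\le2B^2$ put
$$J(U_1,U_2,z)=\zeta_1(U_1)+\zeta_2(U_2)+zv,\qquad z_U=L^2/2+2U^2.$$
We claim that $J(U_1,U_2,z)$ is joined to $\frac12L^2v=J(0,0,z_0)$ whenever $z=z_{U_1}+O(B^2)$. Such a point is 3-tuned for the first fine block. A unit change of $z$ changes the energy by $L^2+O(L)$. So Lemma 3.2, applied once for each unit, joins the point to $J(U_1,U_2,z_{U_1})$.

Now let $(U_1',U_2')$ differ from $(U_1,U_2)$ by one unit in one entry. By (3.3), this change moves $J$ by $O(L)$ and its energy by $O(L^2B^2)$. Hence there is an integer $z'=z_{U_1}+O(B^2)$ for which the energies of $J(U_1',U_2',z')$ and $J(U_1,U_2,z_{U_1})$ differ by $O(L^2)$. Lemma 3.2 joins these two points, and the former is joined to $J(U_1',U_2',z_{U_1'})$ by the previous paragraph. The claim follows. By symmetry, it also holds when $z=z_{U_2}+O(B^2)$.

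Given integers $z,z'\in[L^2/2,L^2/2+8L]$, choose $U_1,U_2$ with $z=z_{U_1}+O(B^2)$ and $z'=z_{U_2}+O(B^2)$. Then $J(U_1,U_2,z)$ and $J(U_1,U_2,z')$ are both joined to $\frac12L^2v$. Their distance is $O(L)$, and their energies differ by $z'^2-z^2$.

Finally, let $\omega\in[L^3,5L^3]$, and let $n$ be the largest integer with $nL^2+n^2\le\omega$. Then $L/2\le n\le5L$, and
$$w=\Big\lfloor\frac{\omega-nL^2-n^2}{2n}\Big\rfloor\in[0,2L].$$
With $z=L^2/2+w$ and $z'=z+n$ we get $z'^2-z^2=nL^2+n^2+2nw=\omega+O(L)$. $\square$

It remains to complete the blocks to the full integer lattice without losing a power of $L$. We use two families, one of which is kept at rest while the other is disturbed.

*Proof of part (b) of the proposition.* By Lemma 3.1 (ii) it suffices to treat $m=53$. Denote the coordinate vectors by $v,v_1,\dots,v_{12},e_1,\dots,e_{40}$. Place one family on $e_1,\dots,e_{19}$ and another on $e_{21},\dots,e_{39}$. In each, the blocks occupy consecutive coordinates in the order fine, level 1, fine, level 2, level 3.

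For $r=1,2$, let $\Lambda_r$ be generated by $v,v_1,\dots,v_{12}$ and the $r$-th family. Put
$$\eta=\tfrac12L^2v+\sum_{l=1}^{12}L^{l+2}v_l.$$
Lemma 3.3 and twelve applications of Lemma 3.1 (ii) show that
$$\eta\text{ absorbs }[0,5L^{15}]\text{ both in }\Lambda_1\text{ and in }\Lambda_2. \tag{3.9}$$
Moreover $\eta$ is joined to the origin in $\mathbb Z^{53}$. Indeed, apply part (a) to the span $\mathbb Z^{40}$ of the $e_i$. Then Lemma 3.1 (i) lets us raise the other thirteen coordinates one unit at a time.

Define a basis of $\mathbb Z^{40}$ by
$$k_0=e_1,\qquad k_i=Le_i-e_{i+1}+\gamma_ie_{i-1}\quad(1\le i\le39),$$
where $\gamma_7=\gamma_{27}=B+1$, $\gamma_{15}=\gamma_{35}=B^2+1$, $\gamma_{18}=\gamma_{38}=B^3+1$, and all other $\gamma_i$ vanish. This basis contains the generators of all ten blocks. Also
$$k_i\perp\Lambda_2\quad(i\le19),\qquad k_i\perp\Lambda_1\quad(i\ge20).$$
Define $p\in\mathbb Z^{40}$ by $p_1=1$ and $p_{i+1}=Lp_i+\gamma_ip_{i-1}$. Then
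$$p\cdot k_0=1,\qquad p\cdot k_i=0\quad(i\ge1),\qquad p_{40}\ge L^{39}. \tag{3.10}$$

Let $T\subset\mathbb R^{40}$ be the orthogonal complement of the ten blocks, so that $p\in T$. Each $k_i$ is orthogonal to all blocks but at most two, and these have at most six generators in total. Let $D_i=O(L^{12})$ be the Gram determinant of those generators, and put $q_i=D_iP_Tk_i$. By Cramer's rule, $q_i-D_ik_i$ is an integer combination of the same generators with coefficients $O(L^{12})$.

Thus $q_i\in T\cap\mathbb Z^{40}$ is a sum of $O(L^{12})$ vectors $\pm k_l$, and either all of them are orthogonal to $\Lambda_1$ or all are orthogonal to $\Lambda_2$. The $q_i$ span $T$, so $p=\sum\theta_iq_i$ with real $\theta_i$. Put
$$q(\lambda)=\sum_i\lfloor\lambda\theta_i\rfloor q_i=\lambda p+O(L^{13}),\qquad0\le\lambda\le L^{15}.$$

We claim that $\eta+y_0+q(\lambda)$ is joined to the origin for $y_0=0$ and for $y_0=3Le_{40}$. This holds for $\lambda=0$, because unit steps along $e_{40}$ join $\eta$ to $\eta+3Le_{40}$. As $\lambda$ increases, $q(\lambda)$ changes by vectors $\pm q_i$. We add these one at a time, and split each into its summands $\pm k_l$.

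Each addition of $\pm q_i$ starts from a point of $\eta+T$. So its intermediate points $\eta+y$ all have $y\perp\Lambda_r$, for one and the same $r$. They also satisfy $y=\lambda p+O(L^{13})$, so (3.10) gives
$$\big||y\pm k_l|^2-|y|^2\big|\le2\lambda+O(L^{14})\le5L^{15}.$$
By (3.9) and Lemma 3.1 (i), consecutive intermediate points are joined. This proves the claim.

Now let $\omega\in[0,5L^{55}]$. Put $\lambda=\omega/(6Lp_{40})\le L^{15}$, $y=q(\lambda)$ and $y'=y+3Le_{40}$. Then
$$\omega':=\omega-(|y'|^2-|y|^2)=O(L^{14}).$$
By (3.9) there are $\xi,\xi'$ joined to $\eta$ in $\Lambda_1$ which realize $\omega'$. Since $y,y'\perp\Lambda_1$, the claim shows that $\xi+y$ and $\xi'+y'$ are joined to the origin. They realize $\omega$. $\square$

## 4. Two estimates on the flow

We identify operators with their matrices in the Fourier basis. For a time dependent matrix $F$ put
$$|F|_s=\sum_{k\in\mathbb Z^d}(1+|k|)^s\sup_{j,t}|F_{j+k,j}(t)|.$$
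This norm is submultiplicative and dominates the operator norm on $H^s$. Write $\mathcal D=i\partial_t+\Delta-V$.

**Lemma 4.1.** *Let $V\in G^{\alpha,\beta}$. There are $c,\ell_0>0$ with the following property. For $\ell\ge\ell_0$, $K=\ell^\alpha$ and $E=\ell^\beta$, there are matrices $P,Q,R$, smooth in $t$, such that*
$$\mathcal DP=P(i\partial_t+\Delta-Q)-R. \tag{4.1}$$
*The matrix $Q$ is block diagonal with respect to the $(K,E)$-clusters. For every $s\ge0$, with $C_s$ independent of $\ell$,*
$$|P|_s+|P^{-1}|_s+|Q|_s\le C_s,\qquad|R|_s\le C_se^{-c\ell}. \tag{4.2}$$

*Proof.* For $\theta>0$ put
$$\|F\|=\sum_{k\in\mathbb Z^d}\sum_{m\ge0}e^{\theta|k|^{1/\alpha}}\frac{\theta^m}{(m!)^\beta}\sup_{j,t}|\partial_t^mF_{j+k,j}(t)|.$$
By Leibniz's rule and the subadditivity of $|k|^{1/\alpha}$, the matrices of finite norm form a Banach algebra. Also $|F|_s\le C_s\|F\|$. Integrating by parts in $x$ and optimizing the number of integrations, we get from (1.4)
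$$|\partial_t^m\hat V(k,t)|\le C^{1+m}(m!)^\beta e^{-c'|k|^{1/\alpha}}.$$
So we can fix $\theta$ with $\|V\|<\infty$.

Let $\Pi F$ be the block diagonal part of $F$, so that $\|\Pi F\|\le\|F\|$. Put $\mathcal LX=i\partial_tX+[\Delta,X]$. With $D_t=-i\partial_t$ and $\Omega=|j|^2-|j'|^2$, we have
$$(\mathcal LX)_{jj'}=-(D_t+\Omega)X_{jj'}.$$
Fix $\chi\in C_0^\infty(-\frac12,\frac12)$ equal to 1 on $[-\frac14,\frac14]$. If $j,j'$ lie in different clusters and $|j-j'|\le K$, then $|\Omega|>E$. For these pairs put
$$(\Gamma F)_{jj'}=-\frac{\chi(D_t/E)}{D_t+\Omega}F_{jj'},$$
and let all other entries of $\Gamma F$ vanish. The functions $\chi(\tau)/(\tau+\Omega/E)$ are uniformly bounded in $H^1(\mathbb R)$. So the multiplier above is a convolution with a kernel of $L^1$ norm at most $C/E$, and
$$\|\Gamma F\|\le CE^{-1}\|F\|. \tag{4.3}$$

Let $\mathcal RF=F-\Pi F-\mathcal L\Gamma F$. Its entries vanish within clusters. Between clusters they equal $F_{jj'}$ if $|j-j'|>K$, and $(1-\chi(D_t/E))F_{jj'}$ otherwise. The entries of the first kind contribute at most $C_se^{-\theta\ell/2}\|F\|$ to $|\mathcal RF|_s$.

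For $m\ge1$, the function $(1-\chi(\tau))\tau^{-m}$ has $H^1$ norm at most $C5^m$. Hence, for $f$ with bounded derivatives of all orders,
$$\|(1-\chi(D_t/E))f\|_\infty\le C(5/E)^m\|f^{(m)}\|_\infty.$$
So the entries of the second kind contribute at most $C_s\big(5m^\beta/(\theta E)\big)^m\|F\|$. Choosing $m=\lfloor(\theta/5e)^{1/\beta}\ell\rfloor$, we obtain
$$|\mathcal RF|_s\le C_se^{-c\ell}\|F\|. \tag{4.4}$$

By (4.3), for large $\ell$ the map
$$Y\mapsto V+V\,\Gamma Y-(\Gamma Y)(\Pi Y)$$
is a contraction of the ball $\|Y\|\le2\|V\|$, and $\|\Gamma Y\|\le\frac12$ on that ball. Let $Y$ be the fixed point. Put $X=\Gamma Y$, $P=I+X$, $Q=\Pi Y$ and $R=\mathcal RY$. Then
$$\mathcal DP-P(i\partial_t+\Delta-Q)=\mathcal LX-(V+VX-XQ)+Q=\mathcal L\Gamma Y-Y+\Pi Y=-R.$$
This is (4.1). The bounds (4.2) follow from (4.4) and the Neumann series. $\square$

The second estimate concerns a single pulse. Write $\phi_j=e^{i(j\cdot x-|j|^2t)}$. Given $j\neq j'$, $0<\epsilon\le1$ and $t_*\in\mathbb R$, put $k=j'-j$, $\omega=|j'|^2-|j|^2$ and
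$$f(t)=\tfrac{\sqrt\pi}2\,\epsilon\,e^{-\epsilon^2(t-t_*)^2},\qquad W(x,t)=2f(t)\cos(k\cdot x-\omega t). \tag{4.5}$$
The function $\vartheta(t)=\int_{-\infty}^tf$ increases from $0$ to $\pi/2$. Put
$$\psi=\cos\vartheta\,\phi_j-i\sin\vartheta\,\phi_{j'}. \tag{4.6}$$

**Lemma 4.2.** *The flow $S_W$ of (1.1) with potential $W$ satisfies*
$$\|S_W(t,t')\psi(t')-\psi(t)\|_{L^2}\le C\epsilon$$
*for all $t,t'$, with an absolute constant $C$.*

*Proof.* With $\nu=2|k|^2\ge2$ we have
$$W\phi_j=f(\phi_{j'}+e^{i\nu t}\phi_{j-k}),\qquad W\phi_{j'}=f(\phi_j+e^{i\nu t}\phi_{j'+k}).$$
Hence
$$(i\partial_t+\Delta-W)\psi=-fe^{i\nu t}\tilde\psi,\qquad\tilde\psi=\cos\vartheta\,\phi_{j-k}-i\sin\vartheta\,\phi_{j'+k}.$$
Put $r=-\nu^{-1}fe^{i\nu t}\tilde\psi$, so that $\|r\|_{L^2}\le\epsilon$. In $(i\partial_t+\Delta)r$, the derivative of $e^{i\nu t}$ produces the term $+fe^{i\nu t}\tilde\psi$. Therefore
$$\|(i\partial_t+\Delta-W)(\psi+r)\|_{L^2}\le C(|f'|+f^2).$$
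The right side has integral at most $C\epsilon$ over $\mathbb R$. The lemma follows from Duhamel's formula and the unitarity of $S_W$. $\square$

## 5. Bounds on Sobolev norms

**Lemma 5.1.** *In the setting of Lemma 4.1, suppose that (2.4) holds with some $N\ge1$. Then for $|t|\le e^{c\ell}$,*
$$\|u(t)\|_{H^s}\le C_s\big(\|u(0)\|_{H^s}+N^s\|u(0)\|_{L^2}\big),$$
*with $C_s$ independent of $\ell$ and $N$.*

*Proof.* By density we may take $u(0)$, and hence $u$, smooth. For $j$ in the cluster $\mathcal C$ put $\mu(j)=N+\min_{j'\in\mathcal C}|j'|$. By (2.4),
$$\tfrac13(N+|j|)\le\mu(j)\le N+|j|. \tag{5.1}$$
Let $M$ be the Fourier multiplier $\mu(j)^s$. It is constant on clusters, so it commutes with $i\partial_t+\Delta-Q$. Since $\mu(j)/\mu(j')\le3(1+|j-j'|)$, we have
$$\|MFM^{-1}\|_{L^2\to L^2}\le3^s|F|_s. \tag{5.2}$$

Put $\tilde u=PMP^{-1}u$. By (4.2) and (5.2), $\|\tilde u\|_{L^2}$ and $\|Mu\|_{L^2}$ are comparable, uniformly in $t$, $\ell$ and $N$. Using $\mathcal Du=0$ and applying (4.1) twice, we find
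$$\mathcal D\tilde u=(PMP^{-1}R-RM)P^{-1}u=\big(PM(P^{-1}R)M^{-1}-R\big)P^{-1}\tilde u.$$
Thus $\|\mathcal D\tilde u\|_{L^2}\le C_se^{-c\ell}\|\tilde u\|_{L^2}$. The flow of (1.1) is unitary, so Duhamel's formula and Gronwall's inequality give $\|\tilde u(t)\|_{L^2}\le e^{C_s}\|\tilde u(0)\|_{L^2}$ for $|t|\le e^{c\ell}$. We conclude by (5.1). $\square$

*Proof of the upper bounds in Theorems 1 and 2.* Given $t$, apply Lemma 5.1 with $\ell=\ell_0+c^{-1}\log(|t|+2)$. By sect. 2 we may take
$$N=2^d\ell^{(d-1)\alpha}(\ell^\beta+\ell^{2\alpha}),$$
and $N=\ell^\beta$ if $d=1$. This gives (1.2) with the exponent (1.5), and in particular Theorem 1 (i). If $d=2$ and $\alpha=\beta=1$, Lemma 2.2 allows $N=\ell^{7/3}\log\ell$, after increasing $\ell_0$. This gives the upper bound in Theorem 1 (iii). $\square$

*Proof of the lower bounds in Theorems 1 and 2.* Let $\beta\ge\alpha$. We treat two cases together:

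(a) $\kappa=(d-1)\alpha+\beta$ and $d\ge1$;

(b) $\kappa=(d+1)\alpha$ and $d\ge54$.

For an integer $Z\ge0$ put $\ell=(Z+2)^{1/\kappa}$. In case (a) take $K=\lceil\ell^\alpha\rceil$ and $E=\lceil\ell^\beta\rceil$. In case (b) take $K=E=B^4$, with $B$ the smallest integer allowed by the proposition for which $B^4\ge\ell^\alpha$. In both cases the proposition shows that the origin absorbs $2Z+1$ in $\mathbb Z^{d-1}$.

By Lemma 3.1 (i), there is a path of $(C\ell^\alpha,C\ell^\beta)$-steps from $(0,Z)$ to $(0,Z+1)$ in $\mathbb Z^{d-1}\times\{Z,Z+1\}$, with $C$ independent of $Z$. After removing loops it has at most $C\ell^C$ points, by Lemma 2.1.

Concatenate these paths for $Z=0,1,\dots$ into a single path $j_0=0,j_1,j_2,\dots$. Let $Z_n,\ell_n$ be the values of $Z,\ell$ belonging to the step from $j_n$ to $j_{n+1}$. Then $\ell_n$ is nondecreasing and $n+1\le C\ell_n^C$. In particular $\sum e^{-\ell_n}<\infty$.

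For a small $\delta>0$ put
$$\epsilon_n=\delta e^{-(\alpha+\beta+1)\ell_n}.$$
Divide $[0,\infty)$ into consecutive intervals $I_0,I_1,\dots$ of lengths $2\epsilon_n^{-2}$. Let $W_n,\psi_n$ be given by (4.5) and (4.6) for the pair $j_n,j_{n+1}$, with $\epsilon=\epsilon_n$ and $t_*$ the midpoint of $I_n$. Define
$$V=\sum_{n\ge0}W_n.$$

We first check the regularity of $V$. By Cauchy's estimate on unit discs, the $m$-th derivative of $e^{-\epsilon^2t^2}$ is bounded by $e\,m!$. The frequencies of $W_n$ satisfy $|k|\le C\ell_n^\alpha$ and $|\omega|\le C\ell_n^\beta$. Using $\ell^m\le m!\,e^\ell$, we get
$$|\partial_x^\mu\partial_t^mW_n|\le\epsilon_ne^{(\alpha+\beta)\ell_n}C^{1+|\mu|+m}(|\mu|!)^\alpha(m!)^\beta.$$
The factors $\epsilon_ne^{(\alpha+\beta)\ell_n}=\delta e^{-\ell_n}$ are summable. So $V\in G^{\alpha,\beta}$, its size is $O(\delta)$, and it tends to zero as $t\to\infty$.

Next we follow the solution with $u(0)=1=\phi_{j_0}$. On $I_n$, the flows of $V$ and $W_n$ differ in the $L^2$ operator norm by at most $\int_{I_n}\|V-W_n\|_\infty\,dt$. The Gaussian tails give
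$$\sum_n\int_{I_n}\|V-W_n\|_\infty\,dt\le\sum_n\int_{\mathbb R\setminus I_n}\|W_n\|_\infty\,dt\le C\sum_n\epsilon_n.$$
For the same reason, $\psi_n$ is within $C\epsilon_n$ of $\phi_{j_n}$ at the left end of $I_n$, and within $C\epsilon_n$ of $-i\phi_{j_{n+1}}$ at the right end. By unitarity, these errors and those of Lemma 4.2 simply add. Hence, for small $\delta$,
$$\|u(t)-(-i)^n\psi_n(t)\|_{L^2}\le C\sum_m\epsilon_m\le\tfrac12\qquad(t\in I_n).$$

The function $\psi_n(t)$ has $L^2$ norm one, and both of its frequencies have last coordinate at least $Z_n$. So for $t\in I_n$,
$$\|u(t)\|_{H^s}\ge\tfrac12(1+Z_n^2)^{s/2}\ge c_s\ell_n^{\kappa s}.$$
On the other hand, $t\le2(n+1)\epsilon_n^{-2}\le Ce^{C\ell_n}$ on $I_n$, so $\log(t+2)\le C\ell_n$. This proves (1.3) and completes Theorem 2. Taking $\alpha=\beta=1$ gives the remaining assertions of Theorem 1. $\square$
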